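\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Bergman kernels at degenerate points:\\ The growth law in finite type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading asymptotics of the Bergman kernel at an arbitrary point of finite type, in every dimension. For the powers $L^k$ of an ample line bundle with a semipositive metric, the kernel is asymptotic to a positive constant times $k^{\lambda}(\log k)^{-\nu}$. On a bounded pseudoconvex domain, at distance $\delta$ along the normal, it is asymptotic to a positive constant times $\delta^{-2-\lambda}|\log\delta|^{-\nu}$. The rational number $\lambda$ and the integer $\nu$ are read from a resolution of singularities. No symmetry, convexity or homogeneity is assumed.
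\end{abstract}

\tableofcontents

\section{Introduction}
Let $(L,h)$ be a Hermitian holomorphic line bundle on a compact complex manifold $Y$ of dimension $n$, equipped with a smooth volume form. The Bergman kernel of $L^k$ on the diagonal is
\begin{equation}
B_k(p):=\sup\Big\{|s(p)|^2_{h^k}\ :\ s\in H^0(Y,L^k),\ \int_Y|s|^2_{h^k}\le1\Big\}.
\end{equation}
It is the one-point function of a determinantal process, which for $n=1$ is a Coulomb gas. Its counterpart for a bounded domain $\Omega\subset\C^{n+1}$ is
\begin{equation}
K_\Omega(x):=\sup\{|f(x)|^2\ :\ f\in\mathcal O(\Omega),\ \|f\|_{L^2(\Omega)}\le1\}.
\end{equation}
If the curvature is positive, then $B_k(p)\sim ck^n$ \cite{Ti}. At distance $\delta$ from a strictly pseudoconvex boundary point, $K_\Omega\sim c\delta^{-2-n}$ \cite{Ho}. It is an old problem to find what replaces these laws when the curvature, or the Levi form, degenerates; see \cite[Problem 4.8]{MM} and the introduction of \cite{MS}.

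For $n=1$ and points of finite type the answer is known. Two-sided estimates are due to Catlin \cite{Ca89}, and complete expansions to Hsiao and Savale \cite{HS} and to Marinescu and Savale \cite{MS}. The latter authors list the higher-dimensional case as open.

In higher dimensions, McNeal \cite{Mc94} obtained sharp estimates on convex domains of finite type. Boas, Straube and Yu \cite{BSY} found the leading term at h-extendible points, where a single weighted homogeneous model suffices; see also \cite{DH}. Herbort \cite{He} showed by an example that logarithms can occur at other points. Kamimoto \cite{Ka} explained them through Newton polyhedra, for potentials that are invariant under a torus. For semipositive line bundles, \cite{Be,HM} treat the set where the curvature is positive. Recently, Chiang \cite{Ch} proved localisation at degenerate points that satisfy a ``good finite-type'' condition, related the leading term to a model weight, and gave an example on $\mathbb P^2$ with growth $k/\log k$. To our knowledge, the order of growth at a general point of finite type has remained unknown, even for real-analytic data.

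In the present work we determine this order and prove that the normalised kernel has a positive limit. A one-dimensional example appears in the analysis by Allard and Lahiry \cite{AL} of a radial Coulomb gas whose density vanishes on a circle. They replace the potential by its first non-vanishing Taylor term, zoom at the scale dictated by that term, and sort the Fourier modes by the place where they concentrate. A window of modes then produces the limit, and the tails are negligible.

A general point of finite type has neither a circle action nor a single leading term. We recover both on the exceptional divisors of a resolution, where the window of modes can be described explicitly. Most of the work lies in the tails. There we use Catlin's theorem \cite{Ca84} on the generic part of each divisor and an induction on the dimension near the rest.

\section{Main results}
\subsection{Presentation of the model}\label{model}
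We treat two settings at once.

\emph{Line bundles.} Let $Y$ be projective and let $h$ be smooth with semipositive curvature. We assume that $p$ lies in the ample locus of $L$. This means that $L$ has a singular metric $h_0$, smooth near $p$, whose curvature dominates a K\"ahler form. It is automatic if $L$ is ample. Choose coordinates $z$ centred at $p$ in which the volume form has density $1$ at $p$, and write $h=e^{-\phi}$ in a local frame with $\phi(0)=0$. We say that $p$ has \emph{finite type} if the hypersurface $\{\Re w+\phi(z)=0\}$ has finite D'Angelo type at $0$.

\emph{Domains.} Let $\Omega\subset\C^{n+1}$ be bounded and pseudoconvex, with smooth boundary near a point $p$ of finite D'Angelo type. After a Euclidean motion, $p=0$ and $\Omega$ is given near $0$ by
\begin{equation}\label{graph}
\Re w+F(z,\Im w)<0,\qquad F(z,v)=\phi(z)+O\big(|v|(|z|+|v|)\big),
\end{equation}
where $\phi(z):=F(z,0)$. This $\phi$ need not be plurisubharmonic (psh).

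In both cases let $T$ be the type and fix an integer $N>T$. A change of frame, or a substitution $w\mapsto w+\text{polynomial}(z)$, removes the pluriharmonic terms of $\phi$ up to order $N$. Then $\phi$ has the following properties.
\begin{enumerate}
\item[(A1)] Its Taylor polynomial $\phi^N$ of degree $N$ contains only terms $z^\alpha\bar z^\beta$ with $\alpha\ne0$ and $\beta\ne0$.
\item[(A2)] $\ord(\phi\circ\gamma)\le T\ord\gamma$ for every non-constant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$.
\item[(A3)] If holomorphic discs $\gamma_i$ tend uniformly to $0$, $c_i\to+\infty$, and $c_i\,\phi\circ\gamma_i\to u$ locally uniformly, then $u$ is subharmonic.
\end{enumerate}
Only (A3) for domains needs an argument. The sets $\{(\tau,w):(\gamma_i(\tau),w/c_i)\in\Omega\}$ are pseudoconvex. By \eqref{graph}, their defining functions converge locally uniformly to $\Re w+u(\tau)$. Hence $\{\Re w+u<0\}$ is pseudoconvex, so $u$ is subharmonic.

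Let $\mm$ be the maximal ideal of $0\in\C^n\subset\mathbb P^n$. A \emph{modification} is a birational morphism $\pi:X\to\mathbb P^n$ from a projective manifold, which is an isomorphism away from $0$, and for which $\mm\mathcal O_X$ is invertible with simple normal crossing support $E=\bigcup E_j$.

\begin{definition}
A modification is \emph{adapted} if every point of $E$ has a neighbourhood on which
\begin{equation}\label{good}
|\phi\circ\pi-P(\mu)|\le\tfrac12\max_{|\zeta|=1}|P(\zeta)|\;|\mu|^d.
\end{equation}
Here $\mu$ is a holomorphic function with zero set $E$, and $P\ne0$ is a homogeneous polynomial of degree $d$ in $\zeta,\bar\zeta$. Both may depend on the neighbourhood.
\end{definition}

We show in Section~\ref{prelim} that adapted modifications exist, and that $\phi\circ\pi$ vanishes to an even order $2a_j$ along $E_j$. Let $A_j-1$ be the order of the Jacobian of $\pi$ along $E_j$. We set
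\begin{equation}\label{exponents}
\lambda:=\min_j\frac{A_j}{a_j},\qquad
\nu+1:=\max_{q\in E}\#\Big\{j:\ q\in E_j,\ \frac{A_j}{a_j}=\lambda\Big\}.
\end{equation}
Thus $\lambda$ is a positive rational number and $\nu\in\{0,\dots,n-1\}$.

\subsection{Statement of results}
Both theorems involve the same constant $c_\phi\in(0,\infty)$. It depends only on the germ of $\phi$ and is defined by the extremal problem \eqref{cphi}.

\begin{theorem}\label{thm1}
In the line bundle setting of Section~\ref{model}, let $p$ be a point of finite type. Then, as $k\to\infty$,
\begin{equation}
B_k(p)=\frac{1+o(1)}{c_\phi}\;\frac{k^{\lambda}}{(\log k)^{\nu}}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\Omega\subset\C^{n+1}$ be a bounded pseudoconvex domain, and let $p$ be a smooth boundary point of finite type with outer unit normal $\mathbf n$. Then, as $\delta\to0^+$,
\begin{equation}
K_\Omega(p-\delta\mathbf n)=\frac{\Gamma(2+\lambda)+o(1)}{4\pi c_\phi}\;\frac{1}{\delta^{2+\lambda}\,|\log\delta|^{\nu}}.
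\end{equation}
\end{theorem}

In particular $\lambda$ and $\nu$ do not depend on the modification. For real-analytic data no assumption on the point is needed.

\begin{corollary}
Theorem~\ref{thm1} holds at every point if $L$ is ample and $h$ is real-analytic and semipositive. Theorem~\ref{thm2} holds at every boundary point of a bounded pseudoconvex domain with smooth real-analytic boundary.
\end{corollary}

Indeed, the boundary of the domain is a compact real-analytic submanifold of a Euclidean space. So is the unit circle bundle of $L^{-m}$ when $L^m$ is very ample. Both are therefore of finite type, by Appendix~\ref{app}(c).

\begin{remark}
The theorems settle the problem at the level of the leading term. We do not obtain a complete asymptotic expansion.
\end{remark}

\subsection{Examples of potentials}
Let $f_1,\dots,f_m$ be polynomials with an isolated common zero at $0$. Let $P_i$ be a subharmonic, non-harmonic, homogeneous polynomial of degree $2d_i$ on $\C$, and take $\phi=\sum_iP_i(f_i)$ with the pluriharmonic terms removed. Along a curve the lowest-order terms are subharmonic and cannot cancel. Hence $a_j$ is the order along $E_j$ of the ideal $(f_1^{d_1},\dots,f_m^{d_m})$, and $\lambda$ is its log canonical threshold. This gives the following values.
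\[
\begin{array}{l|c|c}
\text{potential}&\lambda&\nu\\\hline
(\Re z)^4&1/2&0\\
|z_1z_2|^2+|z_1|^6+|z_2|^6&1&1\\
(\Re (z_1z_2))^4+|z_1|^{10}+|z_2|^{10}&1/2&1\\
(\Re(z_1^2-z_2^3))^4+|z_2|^{14}&5/12&0
\end{array}
\]
The first line is the local model of \cite{AL}, and the second is Herbort's example \cite{He}. The last two potentials are neither torus-invariant nor h-extendible.

Section~\ref{prelim} constructs the modification and a function $\rho$ that measures the size of $\phi$. Section~\ref{norms} isolates the window of modes, and Section~\ref{tails} controls the tails. The two theorems are proved in Section~\ref{proofs}, and Section~\ref{outlook} lists open questions. The results we quote are stated in Appendix~\ref{app}.

\section{Preliminaries and notations}\label{prelim}
We write $dd^c:=i\partial\db$ and $\sigma_u:=i\partial u\wedge\db u$. The symbols $\lesssim$ and $\asymp$ denote inequality and comparability up to constants. Pull-backs are usually left implicit. For two variables, the next lemma is close to a result of Bharali and Stens{\o}nes \cite{BS}.

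\begin{lemma}\label{liouville}
Let $\Phi=\sum_{\alpha+\beta=b}c_{\alpha\beta}t^\alpha\bar t^\beta\ne0$ be a finite sum, with exponents in $\mathbb Z^r$, which is psh on $(\C^*)^r$. If $b=0$, then $\Phi$ is constant. Otherwise $\Phi=P(t^{b/d})$, where $d=\gcd(b)$ and $P=\sum_pc_p\zeta^p\bar\zeta^{d-p}$.

If moreover there is a $j$ such that $\alpha_j,\beta_j>0$ in every term, then only $0<p<d$ occur, $d$ is even, $c_{d/2}>0$ and $|c_p|\le d^2c_{d/2}$.
\end{lemma}

\begin{proof}
A bounded psh function on a connected algebraic torus is constant. This settles the case $b=0$. For $b\neq0$ it shows that $\Phi$ is invariant under the torus $\{t^{b/d}=1\}$. Each monomial is then invariant, so $\alpha$ and $\beta$ are multiples of $b/d$. For the last claim, $\sum p(d-p)c_pe^{i(2p-d)\theta}$ is non-negative and non-zero. Its mean is therefore positive and dominates each Fourier coefficient.
\end{proof}

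A \emph{Hermitian polynomial} on an affine variety is a finite sum of products $f\bar f'$ of regular functions. The next proof is a version of Zariski's compactness argument.

\begin{lemma}\label{resolve}
\begin{enumerate}
\item[(i)] An adapted modification exists.
\item[(ii)] Let $g\ge0$, $g\not\equiv0$, be a Hermitian polynomial on a smooth irreducible affine variety $S$, with $\log g$ psh. There is a projective manifold birational to $S$, near each point of which $g\asymp|f|^2$ for some rational function $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Call a point of $E$ \emph{bad} if it has no neighbourhood as in \eqref{good}. The bad set is compact, and a bad point of a higher modification maps to a bad point. Modifications form a directed set. If none were adapted, Tychonoff's theorem would give a compatible family of bad points, one on each modification. We call them all $q$, and pass to higher modifications when needed.

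Let $e$ generate $\mm^N$ at $q$. Let $V_1$ be the space of polynomials of degree at most $N$ that vanish at $0$. Given $V_i$, make the ideal $(V_i)+\mm^N$ invertible. If $e$ generates it at $q$, stop. Otherwise some $f_i\in V_i$ generates it, and we put
\[
V_{i+1}:=\{f\in V_i:(f/f_i)(q)=0\}.
\]
Each $f_i$ divides $e$. So $f_i$ is a unit times $t^{\alpha_i}$, where $t_1\cdots t_r=0$ is the equation of $E$ at $q$. The exponents $\alpha_i$ are distinct and have positive entries. By (A1),
\[
\phi=\sum_{i,l}c_{il}f_i\bar f_l+O(|z|^{N+1})\qquad\text{near }q.
\]
Now make invertible the ideal generated by $\mm^N$ and by the products $f_if_l$ with $c_{il}\ne0$. If $e$ generated it, we would have $|\phi|\lesssim|z|^N$ near $q$, contrary to (A2). So it is generated by some $t^b=t^{\alpha_i+\alpha_l}$, and on approaching $q$,
\begin{equation}\label{corner}
\phi=\Phi(t)+o(|t^b|),\qquad\Phi=\sum_{\alpha_i+\alpha_l=b}c'_{il}\,t^{\alpha_i}\bar t^{\alpha_l}\ne0.
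\end{equation}
Dilating $t$ and using (A3), we see that $\Phi$ is psh. By Lemma~\ref{liouville}, $\Phi=P(t^{b/d})$. Then $q$ is not bad, which is a contradiction.

(ii) Repeat the argument with all projective manifolds birational to $S$, and without the ideal $\mm^N$. Let $V_1$ be spanned by the functions occurring in $g$, and arrange that the divisors of the $f_i$ have normal crossings. We obtain \eqref{corner} for $g$, with $\alpha_i\in\mathbb Z^r$. Since $g/|t^b|$ is psh, so is the bounded function $\Phi/|t^b|$ on $(\C^*)^r$. It is therefore constant, and $g\asymp|f_i|^2$ near $q$ for some $i$.
\end{proof}

\subsection{Tame functions}
Let $X$ be any projective manifold with a K\"ahler form $\omega_X$ and a simple normal crossing divisor $E=\bigcup E_j$. Let $\|t_j\|\le1$ be a smooth norm of the section defining $E_j$, and put $\|t^a\|:=\prod\|t_j\|^{a_j}$. In local coordinates $(t,s)$ adapted to $E$, the logarithmic metric
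\[
\omega:=\omega_X+\sum_j\sigma_{\log\|t_j\|}
\]
is comparable to $\sum|dt_j/t_j|^2+|ds|^2$.

Polar coordinates in the $t_j$ define a manifold with corners $\hat X$. A function $u$ is \emph{tame of order $a$} if $u/\|t^a\|^2$ is smooth on $\hat X$. By Taylor's formula this holds when $|u|\lesssim\|t^a\|^2$ and $\|t^{a'}\|^2u$ is smooth for some $a'$. The \emph{initial form} of $u$ along $E_j$ is
\[
u_j:=\lim_{r\to0^+}r^{-2a_j}u(\dots,rt_j,\dots).
\]
The difference $u-u_j$ and its first two derivatives in $(\log t,s)$ are $O(|t_j|\,\|t^a\|^2)$.

Suppose that $\ell\le-1$ is smooth and psh, $dd^c\ell\ge\omega_X$, and $-\log\|t_j\|\lesssim-\ell$ for all $j$. For large $A$ the functions $A\ell+\log\|t_j\|$ are psh. Given $c>0$, take $\eps$ small, and let $b$ be the mean of $e^{\eps\ell}$ and the functions $e^{\eps A\ell}\|t_j\|^{\eps}$. Since $dd^ce^{u}=e^u(dd^cu+\sigma_u)$, we get
\begin{equation}\label{smallb}
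0\le b\le e^{\eps\ell}\le1,\qquad dd^cb\gtrsim e^{c\ell}(\omega+\sigma_\ell).
\end{equation}
These bounded functions will absorb all errors that are small by a power.

\subsection{The size function}
\begin{definition}\label{homog}
A \emph{homogeneous model} over a smooth irreducible affine variety $S$ is a non-zero psh function on $\C\times S$ of the form
\[
\varphi(\zeta,s)=\sum_{0<p<d}\zeta^p\bar\zeta^{d-p}\varphi_{p}(s),
\]
where the $\varphi_p$ are Hermitian polynomials. Its \emph{mean} $\varrho=|\zeta|^dg(s)$ is its average over $\arg\zeta$.
\end{definition}

Lemma~\ref{liouville} shows that $d$ is even and $|\varphi|\lesssim\varrho$. Since $\varrho$ is psh, $|e^{f}|g$ is psh for every local holomorphic function $f$. Hence $\log g$ and $\log\varrho$ are psh.

Fix an adapted modification, and let $b_j$ be the order of $\phi$ along $E_j$. By \eqref{good}, $|\phi|\lesssim\|t^b\|$, and $\phi/\|t^b\|$ does not vanish identically on the torus of $\hat X$ over any $q\in E$. By (A1) and (A2), $|z|^T\lesssim\|t^b\|\lesssim|z|^2$, so $\phi$ and $\phi^N$ have the same initial forms. Property (A3) and Lemma~\ref{liouville} apply over every $q$. They show that $b=2a$ is even. They also show that $\phi/\|t^a\|^2$ has the same positive mean over all coordinate circles of the torus over $q$.

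Average $\phi/\|t^a\|^2$ over $\arg t_j$ on the $j$-th face of $\hat X$. The resulting functions are smooth and positive, and they agree at the corners. They therefore extend to a smooth positive function. This gives a tame function $\rho^0\asymp\|t^a\|^2$ whose initial form $\rho_j$ is the circle average of $\phi_j$, for each $j$. The functions $\phi_j$ and $\log\rho_j$ are psh. Comparing with them for the smallest $|t_j|$, we find $c_0>0$ such that, near $E$,
\[
dd^c\log\rho^0\ge-C(\rho^0)^{c_0}\omega,\qquad dd^c\phi\ge-C(\rho^0)^{1+c_0}\omega.
\]
Some divisor $-\sum\beta_jE_j$ with all $\beta_j>0$ is relatively ample. For suitable norms, the function
\begin{equation}\label{ellgerm}
\ell:=\sum_j\beta_j\log\|t_j\|^2+C|z|^2\asymp\log\rho^0
\end{equation}
then satisfies the hypotheses of \eqref{smallb} near $E$. Put $\rho:=\rho^0e^b$, with $b$ as in \eqref{smallb} for a small $c$. Note that $b+|db|_\omega$ is bounded by a positive power of $\rho$. Near $0$ we obtain
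\begin{equation}\label{size}
\begin{gathered}
\log\rho\ \text{is psh},\qquad\rho\asymp\|t^a\|^2,\qquad|z|^T\lesssim\rho\lesssim|z|^2,\\
|\phi|\lesssim\rho,\qquad dd^c\phi\ge-C\rho^{1+c_0}\omega.
\end{gathered}
\end{equation}
For small $r$ the set $D_r:=\{\rho<r\}\subset\C^n$ is a pseudoconvex neighbourhood of $0$. We write
\begin{gather*}
V(r):=r^\lambda|\log r|^\nu,\qquad\|f\|_{k,D}^2:=\int_D|f|^2e^{-k\phi},\\
\M(k,r):=\min\{\|f\|^2_{k,D_r}:f\in\mathcal O(D_r),\ f(0)=1\}.
\end{gather*}
Note that $\M(k,r)$ increases with $r$.

\section{Asymptotic behaviour of the norms}\label{norms}
The sets $D_r$ degenerate as $r\to0$. Nevertheless, a fixed finite window of modes describes the holomorphic functions on them to any given accuracy.

\begin{proposition}\label{window}
For small $r$ we have $\operatorname{Vol}(D_r)\asymp\M(0,r)\asymp V(r)$. Moreover, there is a constant $C_0$ with the following property. For every $\eta>0$ there is an $N'$ such that, for all small $r$ and all $f\in\mathcal O(D_{C_0r})$, some polynomial $Q$ of degree at most $N'$ satisfies
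\[
Q(0)=f(0),\qquad\|f-Q\|_{L^2(D_r)}\le\eta\,\|f\|_{L^2(D_{C_0r})}.
\]
\end{proposition}

\begin{proof}
Cover $E$ by finitely many unit polydiscs $\Delta$, each relatively compact in a chart $(t,s)$ centred on $E$. Put
\[
[f]_r^2:=\sum_\Delta\int_{\Delta\cap\{|t^a|^2<r\}}|f\circ\pi|^2\prod_j|t_j|^{2A_j-2}.
\]
There is a constant $C_1$ such that $\|f\|_{L^2(D_{r/C_1})}\lesssim[f]_r\lesssim\|f\|_{L^2(D_{C_1r})}$. Each domain of integration is complete Reinhardt, so the monomials $t^\alpha s^\beta$ are orthogonal in it.

\textbf{Step 1: Single modes.} The \emph{weight} of $t^\alpha s^\beta$ is $\min_j\mu_j$, where $\mu_j:=(\alpha_j+A_j)/a_j$. In the variables $y_j=-a_j\log|t_j|^2\geq 0$, its squared norm is a constant times
\[
\int_{\sum y_j>|\log r|}e^{-\sum\mu_jy_j}\,dy.
\]
For weight $\mu$ this is $\gtrsim r^\mu$. For the constant function it gives $[1]_r^2\asymp V(r)$. Dilating $y$ by $\log r'/\log r$ shows that any sum $u$ of monomials of weight at least $\mu$ satisfies
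\begin{equation}\label{contract}
[u]_{r'}^2\le\Big(\frac{\log r'}{\log r}\Big)^n\Big(\frac{r'}r\Big)^\mu[u]_r^2,\qquad r'<r<1.
\end{equation}

\textbf{Step 2: Almost orthogonality.} The weight of a germ $f$ is $\min_j(\ord_{E_j}f+A_j)/a_j$. It is the least weight of a monomial that occurs in $f$ in some chart. Weights form a discrete set, and the germs of weight at least $\mu$ form an ideal $\mathcal F_\mu$ of finite codimension. Choose a space of polynomials $G_\mu$ complementary to $\mathcal F_{>\mu}$ in $\mathcal F_\mu$. Since $\mathcal F_{>\lambda}=\mm$, we may take $G_\lambda=\C$.

Let $Q\in G_\mu$ have unit coefficient norm. Then $[Q]_r^2\gtrsim r^\mu$. By \eqref{contract}, its monomials of weight greater than $\mu$ contribute $o(r^\mu)$. Its other monomials are orthogonal to every element of $\mathcal F_{>\mu}$. So the cosine of the angle between $G_\mu$ and $\mathcal F_{>\mu}$, for the norm $[\,\cdot\,]_r$, tends to $0$ with $r$.

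Fix a weight $\mu_*>\lambda$ and write $f=\sum_{\mu<\mu_*}Q_\mu+u$, with $Q_\mu\in G_\mu$ and $u\in\mathcal F_{\mu_*}$. Then $Q_\lambda=f(0)$. For $r$ small, depending only on $\mu_*$, we obtain
\[
|f(0)|^2[1]_r^2+[u]_r^2\le2[f]_r^2.
\]
This proves the first claim. Together with \eqref{contract} it gives $[u]^2_{r/2}\le2^{2-\mu_*}[f]^2_r$. The second claim follows, with $C_0=2C_1^2$ and $\mu_*$ large.
\end{proof}

\section{Control of the tails}\label{tails}
We show that a holomorphic function on $D_{R/k}$ can be corrected slightly so that it extends, with rapid decay, far beyond this set. The usual tool would be a psh bumping of $\phi$ \cite{No,BS}, which is not available here. We work instead with $L^2$ estimates. These can be glued by potentials with self-bounded gradient, in the spirit of \cite{DoF,Mc02}.

\subsection{Gluing $L^2$ estimates}
Let $U$ be a pseudoconvex open subset of a Euclidean space. Let $\Phi$ be a continuous function on $U$, and let $\sigma\ge0$ be a $(1,1)$-form that is continuous off a complex hypersurface.

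\begin{definition}
The pair $(\Phi,\sigma)$ is \emph{$C$-solvable on $U$} if the following holds. For every psh $\psi$, every continuous form $0\le\Theta\le dd^c\psi$ and every closed $(0,1)$-form $f\in L^2_{\rm loc}$, there is a solution of $\db u=f$ with
\[
\int_U|u|^2e^{-\Phi-\psi}\le C\int_U|f|^2_{\sigma+\Theta}\,e^{-\Phi-\psi}.
\]
\end{definition}

We shall use four rules.
\begin{enumerate}
\item[(R1)] If $dd^c(\Phi+b)\ge\sigma$ with $0\le b\le 2$, then the pair is $e^2$-solvable. This is H\"ormander's estimate.
\item[(R2)] Let $(\Phi',\sigma')$ be $C$-solvable. Suppose that $\Phi-\Phi'$ differs by at most $1$ from a psh function, and that $\sigma\le\sigma'+dd^cb$ for a smooth psh $b$ with $0\le b\le1$. Then $(\Phi,\sigma)$ is $e^3C$-solvable. To see this, add both psh functions to $\psi$, and add $dd^cb$ to $\Theta$.
\item[(R3)] We may remove a complex hypersurface from $U$, because $L^2$ solutions extend across it.
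\item[(R4)] Let $\Phi$ be psh, and let $\Psi$ be smooth with $\sigma_\Psi\le dd^c\Psi$. Let $0\le\vartheta_i\le1$ be smooth and supported in $U_i\subset U$, for $1\le i\le I$, with $\sum\vartheta_i\ge1$ and $|\partial\vartheta_i|_{dd^c\Psi}\le C'$. If the pair is $C$-solvable on each $U_i$, then it is $C''$-solvable on $U$, where $C''$ depends only on $C$, $C'$ and $I$.
\end{enumerate}
For (R4), normalise the $\vartheta_i$ to have sum $1$, and let $u_i$ be the local solutions. The form $\sum u_i\db\vartheta_i$ is closed. Solve $\db v=\sum u_i\db\vartheta_i$ by the Donnelly--Fefferman estimate, and take $u=\sum\vartheta_iu_i-v$.

We now construct the pieces that lie near a divisor. Let $(X,E)$ be as in Section~\ref{prelim}. Cover $X$ by finitely many affine sets $X_\alpha=\{s_\alpha\ne0\}$, where the $s_\alpha$ are sections of a positive line bundle. We choose them so that $X_\alpha$ has an \'etale map $x$ to $\C^{\dim X}$, and each $E_j$ that meets $X_\alpha$ is the zero set of a coordinate $x_j$. Put $h_\alpha:=-\log\|s_\alpha\|\ge1$. This function is psh on $X_\alpha$, and $\min_\alpha h_\alpha$ is bounded.

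Every regular function on $X_\alpha$ is $O(e^{Kh_\alpha})$ for some $K$. By the inverse function theorem, for $K$ large, the branch of $x^{-1}$ through a point $y$ is defined on a ball of radius $e^{-Kh_\alpha(y)}$. Where $|x_j|<e^{-Kh_\alpha}$, setting $x_j=0$ thus defines a holomorphic retraction $\Pi$ onto $E_j\cap X_\alpha$. We regard the initial form $u_j$ of a tame function as a function of $(x_j,\Pi)$. After increasing $K$, Taylor's formula gives
\begin{equation}\label{taylor}
|u-u_j|+|d(u-u_j)|_\omega\lesssim e^{Kh_\alpha}|x_j|\,\|t^a\|^2.
\end{equation}

Suppose that $U$ maps holomorphically to $X\setminus E$, avoiding the zeros of the $s_\alpha$. Suppose also that $U$ carries a pluriharmonic function $\Lambda\ge1$ and smooth psh functions $\ell\le-1$ and $\log\rho\le0$, with $dd^c\ell\ge\omega_X$. For $c>0$ put $\eps=c/(2K)$ and
\[
P_{\alpha j}:=\{h_\alpha<\eps\Lambda,\ |x_j|<e^{-c\Lambda}\}\subset U.
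\]
This set is pseudoconvex. On it, the right-hand side of \eqref{taylor} is at most $e^{-c\Lambda/2}\|t^a\|^2$.

Fix a smooth increasing $\chi$ with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. For $K$ large, the function
\[
\vartheta_{\alpha j}:=\Big(1-\chi\Big(\frac{4h_\alpha}{\eps\Lambda}\Big)\Big)\,\chi\Big(\frac{-\log\|t_j\|}{c\Lambda}\Big)
\]
is supported in $P_{\alpha j}$, and it vanishes if $E_j$ misses $X_\alpha$. At a point where $\Lambda$ is large and $-\log\|t_j\|\ge3c\Lambda$, some $\vartheta_{\alpha j}$ equals $1$.

Let $q$ range over the functions $h_\alpha$, $-\log\|t_j\|$ and $-\log\rho$. For large $A$, each $A\ell-q$ is psh. Let $\Psi$ be the mean of $-\log(-u)$ over $u=-\Lambda$, $u=\ell$ and $u=A\ell-q$. Then $\sigma_\Psi\le dd^c\Psi$, and $|\partial u|_{dd^c\Psi}\lesssim|u|$ for each such $u$. Hence
\begin{equation}\label{grad}
|\partial\log\Lambda|_{dd^c\Psi}\lesssim1,\qquad|\partial(q/\Lambda)|_{dd^c\Psi}\lesssim(|\ell|+q)/\Lambda.
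\end{equation}
So these cut-off functions have bounded gradient wherever $|\ell|\lesssim\Lambda$.

\subsection{Homogeneous models}
Let $\varphi$ be a homogeneous model with mean $\varrho=|\zeta|^dg$. We shrink $S$ so that $g>0$, which is possible by Lemma~\ref{resolve}(ii). An irreducible algebraic curve in $\C^*\times S$ is \emph{bounded} if $\varrho$ is bounded on it. The polarisation argument in the next proof goes back to \cite{DF}.

\begin{lemma}\label{null}
If $\varphi$ is harmonic along a germ of complex curve through $y_0\in\C^*\times S$, then $y_0$ lies on a bounded curve.
\end{lemma}

\begin{proof}
For $y,y'$ on the germ, the polarisation of $\varphi$ satisfies
\[
\varphi(y,\bar y')=\varphi(y,\bar y_0)+\varphi(y_0,\bar y')-\varphi(y_0,\bar y_0).
\]
This identity extends to the Zariski closure of the germ. So $\varphi$ is harmonic on an irreducible algebraic curve through $y_0$.

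Suppose that $\varrho$ is unbounded on a branch $(\zeta(\tau),s(\tau))$, $\tau\to0$, at a puncture of this curve. Expand $\varphi(\xi\zeta(\tau),s(\tau))$ in $\tau,\bar\tau$. Its part of lowest order has negative degree, and it is psh in $(\xi,\tau)$. By Lemma~\ref{liouville} it equals $P(\xi^e\tau^{e'})$, where $e'\ne0$ and $P$ is not harmonic. Taking $\xi=1$ gives a contradiction.
\end{proof}

\begin{lemma}\label{dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(i)] The functions $\varphi$ and $\varrho$ are the pull-backs, under a dominant rational map, of a homogeneous model with base of smaller dimension and of its mean.
\item[(ii)] After shrinking, $S=X\setminus E$ with $(X,E)$ as in Section~\ref{prelim}, and $g\asymp\|t^a\|^2$ for some integers $a_j$. There are a pluriharmonic $\Lambda$ and a smooth $\ell$ on $\C^*\times S$ with $dd^c\ell\ge\omega_X$, such that on $\{\varrho<1\}$ we have $\Lambda,-\ell\ge1$ and
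\begin{equation}\label{height}
\Lambda\asymp-\ell\asymp1-\log\varrho-\sum_j\log\|t_j\|.
\end{equation}
Moreover, $\varphi$ is harmonic along no germ of complex curve in $\C^*\times S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\sum c_{il}W_i\overline{W_l}$, with the $W_i$ linearly independent and $(c_{il})$ invertible. The $W_i$ span the same space as the functions $\varphi(\cdot,\bar y)$. This space is graded, so we may take $W_i=\zeta^{p_i}w_i(s)$ with $0<p_i<d$.

Suppose first that $W=(W_i)$ is nowhere an immersion. Let $\zeta'$ be a Laurent monomial in the $W_i$ whose degree in $\zeta$ is $e=\gcd(p_i)$. The functions $W_i/\zeta'^{\,p_i/e}$ map $S$ dominantly to a variety $S'$ of smaller dimension. Then $\varphi$ descends to a homogeneous model over a smooth affine part of $S'$, and (i) holds.

Suppose now that $W$ is generically an immersion. By Lemma~\ref{resolve}(ii) and further blow-ups, we may assume that $S=X\setminus E$ and $g\asymp\|t^a\|^2$. Then $1/g$ is a bounded semipositive metric on $\mathcal L:=\mathcal O(-\sum a_jE_j)$. The map $(\zeta,s)\mapsto(\zeta^{d/2},s)$ is a finite covering of a Zariski open part of the total space of $\mathcal L^{-1}$, and $\varrho$ is the squared norm there. Bounded curves therefore correspond to complete curves in this quasi-projective variety. These form countably many algebraic families.

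We claim that the bounded curves cover no open set. Otherwise, by Baire's theorem, one family is dominant. A local subfamily then gives a non-zero local holomorphic vector field $Z$ that is tangent to bounded curves. On such a curve $\varphi$ is bounded and subharmonic, hence constant. Thus $\sum c_{il}(ZW_i)\overline{W_l}=0$. Polarising gives $ZW_i=0$ for all $i$, a contradiction.

It follows that $dd^c\varphi>0$ somewhere. Indeed, otherwise its kernel would foliate an open set by complex leaves on which $\varphi$ is pluriharmonic, and Lemma~\ref{null} would contradict the claim. By averaging, $dd^c\varrho>0$ somewhere, and so $dd^c\log g>0$ somewhere. Hence $\mathcal L$ is big, by Appendix~\ref{app}(d). (If $S$ is a point, take $f=1$ and $m=1$ below.)

By Kodaira's lemma, some $\mathcal L^m$ has a section $f$ whose divisor contains $E$ and an ample divisor. Blow up inside this divisor until it has simple normal crossings, and rename its support $E$. There is then an ample divisor $\sum n_jE_j$, and
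\[
|\zeta^{md/2}f|^2\asymp\varrho^m\prod_j\|t_j\|^{2e_j}\qquad\text{with all }e_j\ge1.
\]
Choose the norms so that $\omega_X:=-dd^c\sum n_j\log\|t_j\|^2$ is K\"ahler. Put
\[
\Lambda:=A-\log|\zeta^{md/2}f|^2,\qquad\ell:=-A\Lambda-\sum_jn_j\log\|t_j\|^2,
\]
with $A$ large. This gives \eqref{height}.

Finally, $\ell$ is bounded above on a bounded curve, so it is constant there. Since $dd^c\ell\ge\omega_X$, the curve is a fibre $\C^*\times\{s\}$. But fibres are not bounded. So there are no bounded curves, and Lemma~\ref{null} gives the last assertion.
\end{proof}

\begin{proposition}\label{gainmodel}
Given a homogeneous model and $B>0$, there is a constant $C$ with the following property. For every $M$ there is an $R_0$ such that $(R\varphi,M\sigma_\varrho)$ is $C$-solvable on $U$ for all $R\ge R_0$. Here $U$ is any pseudoconvex open set with a holomorphic map to $\{\varrho<B\}$ that is submersive on a dense set.
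\end{proposition}

The point is that $C$ does not depend on $M$.

\begin{proof}
We use induction on $\dim S$. Rescaling $\zeta$, we may take $B=1$. By (R3) we may shrink $S$ and remove $\{\zeta=0\}$ and the zeros of the $s_\alpha$. In case (i) of Lemma~\ref{dichotomy} the induction hypothesis applies at once. So assume case (ii). If $S$ is a point, then $E$ is empty and Step 2 is void.

\textbf{Step 1: The cover.} By \eqref{height} there is a $c>0$ such that, where $\Lambda$ is large, either $-\log\varrho\ge3c\Lambda$ or some $-\log\|t_j\|\ge3c\Lambda$. For a large number $\Lambda_0$ we use the following pieces and cut-off functions:
\[
\begin{array}{ll}
\{\varrho<e^{-c\Lambda_0}\},&\chi(\Lambda/\Lambda_0)\,\chi\big(-\log\varrho/(c\Lambda)\big);\\[2pt]
P_{\alpha j}\cap\{\Lambda>\Lambda_0\},\qquad&\chi(\Lambda/\Lambda_0)\,\vartheta_{\alpha j};\\[2pt]
\{\Lambda<4\Lambda_0\},&1-\chi(\Lambda/\Lambda_0).
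\end{array}
\]
By \eqref{grad}, rule (R4) applies with constants independent of $\Lambda_0$. On the first piece $M\varrho^2\le1$ once $\Lambda_0$ is large, and $dd^c(M\varrho^2)\ge M\sigma_\varrho$. So (R1) applies there.

\textbf{Step 2: Pieces near $E$.} The coefficients $\varphi_p$ are tame of order $a$. The initial form $\varphi'$ of $\varphi$ along $E_j$ is psh and non-zero, and it is homogeneous in $\zeta$ and in $x_j$ separately. By Lemma~\ref{liouville}, it depends on these two variables only through a monomial $\zeta'=\zeta^ex_j^{e'}$ with $e\ge1$. It is therefore a homogeneous model over
\[
S':=(E_j\cap X_\alpha)\setminus\bigcup_{i\ne j}E_i,
\]
and its mean $\varrho'$ is the initial form of $\varrho$. On the piece, \eqref{taylor} gives
\begin{equation}\label{transplant}
|\varphi-\varphi'|+|\varrho-\varrho'|\lesssim e^{-c\Lambda/2},\qquad
\sigma_\varrho\le2\sigma_{\varrho'}+C'e^{-c\Lambda}(\omega+\sigma_\ell).
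\end{equation}
Here we used that $\omega+\sigma_\ell$ dominates $|d\zeta/\zeta|^2$.

For large $\Lambda_0$ the submersion $(\zeta',\Pi)$ maps the piece into $\{\varrho'<2\}$. By induction there is an $R'$, depending on $M$ but not on $\Lambda_0$, such that $(R'\varphi',2M\sigma_{\varrho'})$ is solvable on the piece. The constant is independent of $M$.

Now choose $\Lambda_0$ large in terms of $M$ and $R'$. By \eqref{smallb} and \eqref{transplant},
\[
R'|\varphi-\varphi'|\le1,\qquad M\sigma_\varrho\le2M\sigma_{\varrho'}+dd^cb.
\]
Since $(R-R')\varphi$ is psh for $R\ge R'$, rule (R2) applies.

\textbf{Step 3: The remaining piece.} With $\Lambda_0$ fixed, the set $\{\varrho<1,\ \Lambda<4\Lambda_0\}$ is relatively compact in $\C^*\times S$, by \eqref{height}. The real-analytic pseudoconvex hypersurface $\{|w|^2e^{\varphi}=1\}$ over $\C^*\times S$ contains no complex curve, by Lemma~\ref{dichotomy}(ii). By Appendix~\ref{app}(c), near the relevant compact part of it there is a smooth function $0\le\beta\le1$ whose complex Hessian is as large as we wish.

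Averaging over $\arg w$, we may write $\beta=\beta(y,\log|w|^2)$. Put $b(y):=\beta(y,-\varphi(y))$. The chain rule gives $dd^cb\ge M\sigma_\varrho-R''dd^c\varphi$, where $R''$ bounds the derivative of $\beta$ in its last variable. So (R1) applies for $R\ge R''$, and (R4) completes the proof.
\end{proof}

\subsection{Extension with decay}
We return to the germ $\phi$ and its size function $\rho$.

\begin{proposition}\label{gain}
There are $C$ and $\eps_0>0$ with the following property. For every $M$ there is an $R$ such that, for all small $r$, the pair $(k\phi,Mr^{-2}\sigma_\rho)$ is $C$-solvable on $D_r$ whenever $R\le kr\le r^{-\eps_0}$.
\end{proposition}

\begin{proof}
By (R3) we may remove $\{z_1=0\}$ and the zeros of the $s_\alpha$, and lift to the adapted modification. Take $\eps_0<c_0$. By \eqref{size}, $dd^c(k\phi)\ge-C\rho^{c_0-\eps_0}\omega$ on $D_r$. So $k\phi+b$ is psh for a function $b$ as in \eqref{smallb}. Rule (R4) therefore applies, at the cost of a fixed factor.

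Take the constant $\Lambda=\log(1/r)$, and $\ell$ as in \eqref{ellgerm}. For small $c$, at each point of $D_r$ some $-\log\|t_j\|$ is at least $3c\Lambda$. Put $\vartheta_0:=\chi(-\log\rho/\Lambda)$. We use the piece $D_{r^{3/2}}$ with cut-off $\vartheta_0$, and the pieces $P_{\alpha j}$ with cut-offs $(1-\vartheta_0)\vartheta_{\alpha j}$. The gradients are supported in $\{\rho\ge r^3\}$, where $|\ell|\lesssim\Lambda$. They are bounded by \eqref{grad}.

On $D_{r^{3/2}}$ we have $Mr^{-2}\rho^2\le1$ for small $r$, so (R1) applies.

On $P_{\alpha j}$, the initial form $\phi_j$ is that of the polynomial $\phi^N$. It is therefore a homogeneous model of degree $2a_j$, with $\zeta=x_j$ and mean $\rho_j$. By \eqref{taylor} and the definition of $\rho$, there is a $c_1>0$ such that
\[
|\phi-\phi_j|+|\rho-\rho_j|+|d(\rho-\rho_j)|_\omega\lesssim r^{c_1}\rho.
\]
Apply Proposition~\ref{gainmodel} with $B=2$ to the map $(r^{-1/(2a_j)}x_j,\Pi)$. It shows that $(k\phi_j,2Mr^{-2}\sigma_{\rho_j})$ is solvable for $kr\ge R$, with a constant independent of $M$. We may assume that $\eps_0<c_1\le1$. For small $r$ we then have $k|\phi-\phi_j|\le1$ and, by \eqref{smallb},
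\[
Mr^{-2}(\sigma_\rho-2\sigma_{\rho_j})\le CM(\rho/r)^2r^{2c_1}\omega\le CM\rho^{2c_1}\omega\le dd^cb.
\]
Rules (R2) and (R4) finish the proof.
\end{proof}

The derivatives in $k$ in the next statement are needed only for Theorem~\ref{thm2}. We write $A^2$ for the Bergman space.

\begin{proposition}\label{extend}
Given an integer $m\ge0$ and $0<\eta\le\frac12$, there are $R$ and $r_*>0$ with the following property. Let $r_j=4^jr_0$ with $r_J\le r_*$. Let $k$ range over an interval on which $kr_0\ge R$ and $kr_J\le\frac12r_J^{-\eps_0}$. Let $f_k^0\in A^2(D_{r_0})$ depend smoothly on $k$, and put
\[
\mathcal N_k:=\max_{i\le m}r_0^{-i}\|\partial_k^if^0_k\|_{k,D_{r_0}}.
\]
Then there is a smooth family $f_k\in A^2(D_{r_J})$ with $f_k(0)=f_k^0(0)$ and
\begin{align}
\|\partial_k^if_k\|_{k,D_{r_J}}&\le\|\partial_k^if_k^0\|_{k,D_{r_0}}+2\eta\,r_0^i\,\mathcal N_k\qquad(0\le i\le m),\label{ext1}\\
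\|f_k\|_{k,D_{r_J}\setminus D_{r_J/4}}&\le(r_0/r_J)^m\mathcal N_k.\label{ext2}
\end{align}
\end{proposition}

\begin{proof}
Fix a smooth $0\le\kappa\le1$ with $\kappa=1$ on $[0,\frac14]$ and $\kappa=0$ on $[\frac12,\infty)$. Put $\kappa_j:=\kappa(\rho/r_j)$ and $\Sigma_j:=D_{r_j}\setminus D_{r_j/4}$.

For $f\in A^2(D_{r_j})$, let $T_{j,k}f$ be the minimal solution of $\db u=f\db\kappa_j$ on $D_{r_{j+1}}$, for the weight $k\phi+n\log(\rho/r_{j+1})$. The second term of this weight is psh and negative, and it is bounded on $\Sigma_j$. Proposition~\ref{gain} therefore gives
\begin{equation}\label{T}
\|T_{j,k}f\|_{k,D_{r_{j+1}}}\le CM^{-1/2}\|f\|_{k,\Sigma_j}.
\end{equation}
The solution is holomorphic near $0$. It vanishes at $0$, because $\rho^{-n}\gtrsim|z|^{-2n}$ is not integrable.

Let $\theta(\cdot-l)$, $l\in\mathbb Z$, be a smooth partition of unity with $\theta$ supported in $[-1,1]$. Define
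\[
u^j_k:=\sum_l\theta(kr_{j+1}-l)\,T_{j,\,l/r_{j+1}}f^j_k,\qquad f_k^{j+1}:=\kappa_jf_k^j-u_k^j.
\]
Then $f^{j+1}_k$ is holomorphic on $D_{r_{j+1}}$ and has the same value at $0$ as $f_k^j$. Since $|\phi|\lesssim r_{j+1}$ on this set, changing $k$ by $1/r_{j+1}$ changes the norms by a bounded factor. So \eqref{T} and Leibniz's rule give
\[
\max_{i\le m}r_{j+1}^{-i}\|\partial_k^iu_k^j\|_{k,D_{r_{j+1}}}\le C_mM^{-1/2}\max_{i\le m}r_j^{-i}\|\partial_k^if_k^j\|_{k,\Sigma_j}.
\]
Choose $M$ so that $C_mM^{-1/2}\le4^{-m}\eta$. On $\Sigma_{j+1}$ we have $f_k^{j+1}=-u_k^j$. By induction, the left-hand side is at most $(4^{-m}\eta)^{j+1}\mathcal N_k$. For $f_k:=f_k^J$ this gives \eqref{ext2}, and summing over $j$ gives \eqref{ext1}.
\end{proof}

\section{Asymptotics of the Bergman kernels}\label{proofs}
\subsection{The local extremal problem}
\begin{proposition}\label{limit}
There is a constant $c_\phi\in(0,\infty)$ such that, with $k$ real,
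\begin{equation}\label{cphi}
c_\phi=\sup_{R>0}\,\liminf_{k\to\infty}\frac{\M(k,R/k)}{V(1/k)}=\sup_{R>0}\,\limsup_{k\to\infty}\frac{\M(k,R/k)}{V(1/k)}.
\end{equation}
\end{proposition}

\begin{proof}
For fixed $R$ the function $k\phi$ is bounded on $D_{R/k}$. So $\M(k,R/k)\asymp V(1/k)$, by Proposition~\ref{window}. Given $\eta$, let $R$ be as in Proposition~\ref{extend} with $m=0$. For every fixed $R'\ge R$ and all large $k$,
\begin{equation}\label{stable}
\M(k,R/k)\le\M(k,R'/k)\le(1+2\eta)^2\M(k,R/k).
\end{equation}

It remains to exclude oscillation in $k$. Using continuous semialgebraic norms of the $t_j$, we get a semialgebraic family of sets $D'_k$ with $D_{R/k}\subset D_k'\subset D_{CR/k}$. Put
\[
\M'(k):=\min\Big\{\int_{D_k'}|Q|^2e^{-k\phi^N}:\ \deg Q\le N',\ Q(0)=1\Big\}.
\]
On $D_k'$ we have $k|\phi-\phi^N|\lesssim k\rho|z|\to0$. Apply Proposition~\ref{window} to the minimiser of $\M(k,C_0CR/k)$, with an accuracy that is small in terms of $R$ and $\eta$. For $N'$ large, and then $k$ large, \eqref{stable} gives
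\[
1-\eta\le\M'(k)/\M(k,R/k)\le(1+2\eta)^3.
\]
The function $\M'$ is a rational function of the integrals of $z^\alpha\bar z^\beta e^{-k\phi^N}$ over $D_k'$. The integrands are globally subanalytic in $(k,z)$, since $k\phi^N$ is bounded on $D'_k$. By Appendix~\ref{app}(e), the bounded function $\M'(k)/V(1/k)$ has a limit. As $\eta$ is arbitrary, \eqref{cphi} follows.
\end{proof}

From now on we fix $\eps:=\frac14\min(\eps_0,1/T)$. We shall use that $|\nabla\rho|\lesssim\rho^{-C}$ in the Euclidean metric. This holds because $\pi^{-1}$ is rational and regular away from $0$. Exponents called $C$ below do not depend on $m$.

\subsection{Proof of Theorem~\ref{thm1}}
Restricting sections to $D_{R/k}$ gives $B_k(p)\le(1+o(1))/\M(k,R/k)$ for every $R$. Hence $\limsup B_k(p)V(1/k)\le1/c_\phi$.

For the lower bound, fix $\eta$ and a large $m$, and let $R$ be as in Proposition~\ref{extend}. Take $r_0=R/k$ and $r_J\asymp k^{\eps-1}$. Apply the proposition to the minimiser of $\M(k,r_0)$, regarded as a constant family. We obtain $f\in\mathcal O(D_{r_J})$ with
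\[
f(0)=1,\qquad\|f\|_{k,D_{r_J}}^2\le\big((1+2\eta)^2c_\phi+o(1)\big)V(1/k),\qquad\|f\db\kappa_J\|_{k,D_{r_J}}\lesssim k^{C-\eps m}.
\]
For a fixed large $k_0$, the curvature of $h^{k-k_0}h_0^{k_0}$ exceeds that of $K_Y$ by a K\"ahler form. Moreover $h\lesssim h_0$ on $Y$, and $h\asymp h_0$ near $p$. By Appendix~\ref{app}(b) we can solve $\db u=f\db\kappa_J$ on $Y$ with $\|u\|_{h^k}\lesssim k^{C-\eps m}$.

The section $u$ is holomorphic on the ball $|z|<k^{-1/2}$, where $k\phi$ is bounded. So $|u(p)|\lesssim k^{C-\eps m}$. For large $m$, the holomorphic section $\kappa_Jf-u$ shows that
\[
\liminf_{k\to\infty}B_k(p)V(1/k)\ge(1+2\eta)^{-2}/c_\phi.
\]
Letting $\eta\to0$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm2}}
Our changes of coordinates preserve volume and send $p-\delta\mathbf n$ to $(0,-\delta)$. Put
\[
G_r:=\{(z,w):z\in D_r,\ \Re w+\phi(z)<0\}.
\]
By the Paley--Wiener theorem, the elements of $A^2(G_r)$ have the form
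\begin{equation}\label{PW}
H(z,w)=\int_0^\infty H_k(z)e^{kw/2}dk,\qquad\|H\|^2_{L^2(G_r)}=4\pi\int_0^\infty\|H_k\|^2_{k,D_r}\frac{dk}k,
\end{equation}
with $H_k$ holomorphic. Since $\eps<1/(2T+1)$, \eqref{graph} and \eqref{size} give, for small $\delta$,
\begin{equation}\label{rigid}
|F(z,v)-\phi(z)|\le\delta^{1+\eps}\qquad\text{when }\rho(z)+|v|\lesssim\delta^{1-\eps}.
\end{equation}

\textbf{Step 1: Upper bound.} Fix $R'$ and put $B=\delta^{1-\eps}$. For $|a|\le B/2$, the map $w\mapsto w/(1-w/B)$ sends $\{\Re w<a\}$ into $\{|w|\le B,\ \Re w<a+2a^2/B\}$. By \eqref{rigid}, for small $\delta$ the map
\[
(z,w)\mapsto\Big(z,\ \frac w{1-w/B}-\delta^{1+\eps/2}\Big)
\]
embeds $G_{R'\delta}$ in $\Omega$. The preimage of $(0,-\delta)$ is a point $(0,-\delta')$ with $\delta'\sim\delta$, and the Jacobian there tends to $1$. So \eqref{PW} gives
\[
K_\Omega(0,-\delta)\le\frac{1+o(1)}{4\pi}\int_0^\infty\frac{k\,e^{-k\delta'}}{\M(k,R'\delta)}\,dk.
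\]
Given $\eta$, choose $R$ such that $\M(k,R/k)\ge(1-\eta)c_\phi V(1/k)$ for large $k$. The range $k\ge R/(R'\delta)$ contributes to the integral at most
\[
\frac{\Gamma(2+\lambda)+o(1)}{(1-\eta)\,c_\phi\,\delta^2V(\delta)}.
\]
In the other range, $\M(k,R'\delta)\gtrsim e^{-CR}V(R'\delta)$ by Proposition~\ref{window}. For small $\delta$, that range contributes at most $C_RR'^{-2-\lambda}/(\delta^2V(\delta))$. Let $\delta\to0$, then $R'\to\infty$, and then $\eta\to0$.

\textbf{Step 2: A test function.} Fix a non-zero $0\le a\in C_c^\infty(0,\infty)$, a large $m$ and a small $\eta_1$. Let $R$ be as in Proposition~\ref{extend} with $\eta=\eta_1^{m+1}$. Take $r_0=R'\delta$, with $R'$ so large that $kr_0\ge R$ on the support of $a(k\delta)$. Take $r_J\asymp\delta^{1-\eps}$.

Let $g_l$ be the minimiser of $\M(l\eta_1/r_0,r_0)$, and put
\[
f^0_k:=\sum_l\theta(kr_0/\eta_1-l)\,g_l.
\]
Since $|\phi|\lesssim r_0$ on $D_{r_0}$, we have
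\[
f_k^0(0)=1,\qquad\|f_k^0\|_{k,D_{r_0}}^2\le e^{C\eta_1}\M(k,r_0),\qquad\mathcal N_k^2\le C_m\eta_1^{-2m}\M(k,r_0).
\]
By \eqref{ext1} and \eqref{cphi}, the extension $f_k$ satisfies
\[
\|f_k\|^2_{k,D_{r_J}}\le(1+C_m\eta_1+o(1))\,c_\phi V(1/k).
\]
Define $H:=\delta\int a(k\delta)f_k(z)e^{kw/2}dk$, which is entire in $w$. Then
\begin{equation}\label{test}
\begin{aligned}
H(0,-\delta)&=\int a(x)e^{-x/2}dx,\\
\|H\|^2_{L^2(G_{r_J})}&\le(1+C_m\eta_1+o(1))\,4\pi c_\phi\,\delta^2V(\delta)\int a(x)^2x^{-1-\lambda}dx.
\end{aligned}
\end{equation}
Integrating by parts $m$ times in $k$ and using \eqref{ext1}, we get $\|w^mH\|_{L^2(G_{r_J})}\lesssim\delta^m$. Together with \eqref{ext2}, this shows that $H$ has norm $O(\delta^{\eps m})$ on the part of $G_{r_J}$ where $\rho\ge r_J/4$ or $|w|\ge r_J/4$. Translating $G_{r_J}$ by $\delta^{1+\eps}$ in $w$ changes these bounds only by a factor $1+o(1)$.

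\textbf{Step 3: Lower bound.} Put $\tilde\kappa:=\kappa(\rho/r_J)\,\kappa(|w|/r_J)$. By \eqref{rigid}, its support in $\Omega$ lies in the translate of $G_{r_J}$. H\"ormander's estimate on $\Omega$ solves $\db u=H\db\tilde\kappa$ with $\|u\|_{L^2(\Omega)}\lesssim\delta^{\eps m-C}$. The function $u$ is holomorphic on the ball of radius $\delta/2$ about $(0,-\delta)$, so $|u(0,-\delta)|\lesssim\delta^{\eps m-C}$.

For large $m$ these errors are negligible. Test $K_\Omega$ with $\tilde\kappa H-u$, use \eqref{test}, and let $\eta_1\to0$. We obtain
\[
\liminf_{\delta\to0}\,\delta^2V(\delta)K_\Omega(0,-\delta)\ge\frac1{4\pi c_\phi}\cdot\frac{\big(\int a\,e^{-x/2}dx\big)^2}{\int a^2x^{-1-\lambda}dx}.
\]
The supremum of the last quotient over $a$ is $\int_0^\infty x^{1+\lambda}e^{-x}dx=\Gamma(2+\lambda)$.\qed

\section{Discussion and outlook}\label{outlook}
At a point of finite type, the Bergman kernel grows like the inverse volume of the sets $\{\rho<r\}$. The exponents are given by the classical formula \eqref{exponents} for such volumes. This holds although $\phi$ may change sign and may vanish on large real sets. The function that enters is its circle average $\rho$, which is defined only after a resolution.

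Three questions are left open. The first is the complete expansion asked for in \cite{MS}. Our proof of convergence gives no rate. The second is a closed formula for $c_\phi$. We expect that it can be computed from the homogeneous models on the strata that realise \eqref{exponents}. The third is uniformity in the point. The modification depends on $p$, so our results do not describe the transition between points with different exponents.

\appendix
\section{Quoted results}\label{app}
\begin{enumerate}
\item[(a)] \emph{Resolution} \cite{Hi}. A non-zero ideal sheaf on a projective manifold becomes invertible after blow-ups with smooth centres over its zero set. The resulting divisor can be taken to have simple normal crossings, together with any given simple normal crossing divisor.

\item[(b)] \emph{$L^2$ estimates} \cite{Ho,De,DoF}; see \cite{Bl} for this formulation. Let $U$ be pseudoconvex, let $\Phi$ be psh, and let $f$ be a closed $(0,1)$-form. If $dd^c\Phi\ge\sigma\ge0$, there is a solution of $\db u=f$ with
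\[
\int|u|^2e^{-\Phi}\le\int|f|^2_\sigma e^{-\Phi}.
\]
If $\sigma_\Psi\le dd^c\Psi$, there is a solution with
\[
\int|u|^2e^{-\Phi}\le4\int|f|^2_{dd^c\Psi}e^{-\Phi}.
\]
The first estimate also holds on a projective manifold, for $(n,1)$-forms with values in a line bundle whose singular metric has curvature at least a K\"ahler form $\sigma$.

\item[(c)] \emph{Finite type.} A compact real-analytic subset of $\C^m$ contains no germ of complex curve \cite{DF}. A real-analytic hypersurface without such germs has finite type \cite{DA}. Near a point of finite type, a smooth pseudoconvex hypersurface has Catlin's property (P) \cite{Ca84,Ca87}: on a fixed neighbourhood of the point in the hypersurface, there are smooth ambient functions $0\le\beta\le1$ with arbitrarily large complex Hessian. The same then holds for every compact subset of a finite type pseudoconvex hypersurface in a complex manifold. Indeed, local functions $\beta_i$ glue as $\sum\theta_i^2e^{\beta_i-1}$, where $\sum\theta_i^2=1$.

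\item[(d)] \emph{Bigness} \cite{Bo}. A line bundle on a projective manifold is big if it has a singular metric with semipositive curvature that is smooth and strictly positive on some open set.

\item[(e)] \emph{Parameter integrals} \cite{CLR,DM}. The integrals of a globally subanalytic family of integrable functions are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. A bounded function of one real variable that is definable in this structure has a limit at infinity.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{AL} M. Allard, S. Lahiry, Critical phenomena in 2D Coulomb gas: Birth of a gap, arXiv:2509.24529.
\bibitem{Be} R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, Amer. J. Math. 131 (2009).
\bibitem{BS} G. Bharali, B. Stens{\o}nes, Plurisubharmonic polynomials and bumping, Math. Z. 261 (2009).
\bibitem{Bl} Z. B{\l}ocki, Cauchy--Riemann meet Monge--Amp\`ere, Bull. Math. Sci. 4 (2014).
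\bibitem{BSY} H. Boas, E. Straube, J. Yu, Boundary limits of the Bergman kernel and metric, Michigan Math. J. 42 (1995).
\bibitem{Bo} S. Boucksom, On the volume of a line bundle, Internat. J. Math. 13 (2002).
\bibitem{Ca84} D. Catlin, Global regularity of the $\db$-Neumann problem, Proc. Sympos. Pure Math. 41 (1984).
\bibitem{Ca87} D. Catlin, Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains, Ann. of Math. 126 (1987).
\bibitem{Ca89} D. Catlin, Estimates of invariant metrics on pseudoconvex domains of dimension two, Math. Z. 200 (1989).
\bibitem{Ch} Y.-L. Chiang, Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points, arXiv:2609.24869.
\bibitem{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. 44 (2000).
\bibitem{DA} J. D'Angelo, \emph{Several Complex Variables and the Geometry of Real Hypersurfaces}, CRC Press (1993).
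\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{DF} K. Diederich, J. E. Forn{\ae}ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978).
\bibitem{DH} K. Diederich, G. Herbort, Pseudoconvex domains of semiregular type, in \emph{Contributions to Complex Analysis and Analytic Geometry}, Vieweg (1994).
\bibitem{DoF} H. Donnelly, C. Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, Ann. of Math. 118 (1983).
\bibitem{DM} L. van den Dries, C. Miller, On the real exponential field with restricted analytic functions, Israel J. Math. 85 (1994).
\bibitem{He} G. Herbort, Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type, Manuscripta Math. 45 (1983).
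\bibitem{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964).
\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, Acta Math. 113 (1965).
\bibitem{HM} C.-Y. Hsiao, G. Marinescu, Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles, Comm. Anal. Geom. 22 (2014).
\bibitem{HS} C.-Y. Hsiao, N. Savale, Bergman--Szeg\H{o} kernel asymptotics in weakly pseudoconvex finite type cases, J. Reine Angew. Math. 791 (2022).
\bibitem{Ka} J. Kamimoto, Newton polyhedra and the Bergman kernel, Math. Z. 246 (2004).
\bibitem{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser (2007).
\bibitem{MS} G. Marinescu, N. Savale, Bochner Laplacian and Bergman kernel expansion of semipositive line bundles on a Riemann surface, Math. Ann. 389 (2024); arXiv:1811.00992.
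\bibitem{Mc94} J. McNeal, Estimates on the Bergman kernels of convex domains, Adv. Math. 109 (1994).
\bibitem{Mc02} J. McNeal, A sufficient condition for compactness of the $\db$-Neumann operator, J. Funct. Anal. 195 (2002).
\bibitem{No} A. Noell, Peak functions for pseudoconvex domains in $\C^n$, in \emph{Several Complex Variables (Stockholm, 1987/1988)}, Princeton Univ. Press (1993).
\bibitem{Ti} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, J. Differential Geom. 32 (1990).
\end{thebibliography}
\end{document}
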